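# Random walk on the uniform infinite planar quadrangulation converges to Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on the uniform infinite planar quadrangulation (UIPQ) converges, in the quenched sense and with its time parametrization, to Liouville Brownian motion on the $\sqrt{8/3}$-quantum cone. Discrete harmonic functions converge as well. We also show that the resistance to distance $r$ is of order $\log r$, and that the displacement after $n$ steps is $n^{1/4+o(1)}$, the exponent conjectured by Benjamini and Curien. The proof rests on a new encoding of the UIPQ by a planar walk with i.i.d. steps.

## 1. Introduction

Ménard [Mé] proved that the infinite quadrangulations of Chassaing–Durhuus and of Krikun have the same law, now called the UIPQ. It is the basic discrete model of two-dimensional quantum gravity. A central conjecture is that its harmonic functions and random walk are described at large scales by Liouville quantum gravity with $\gamma=\sqrt{8/3}$. We prove this.

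### Previous results

- **The UIPQ** is recurrent [GN]. Benjamini and Curien [BC] bounded its displacement exponent by $1/3$ and conjectured the value $1/4$. Curien and Marzouk [CM] improved $1/3$ slightly.
- **For the loopless uniform infinite triangulation (UIPT)**, Gwynne and Miller [GM] obtained a polylogarithmic upper bound on the resistance, and Gwynne and Hutchcroft [GH] completed the proof of the exponent $1/4$. They note that their proof does not apply to the UIPQ, for lack of an encoding with i.i.d. steps.
- **For mated-CRT maps**, which are built from the continuum surface, the Tutte embedding converges [GMS1] and the walk converges to Liouville Brownian motion [BG].
- **In 2026**, Holden [Ho] proved convergence of the Tutte embedding, and of the walk modulo time change, for tree-weighted maps (see also [HY]). The preprints [OA] obtain Liouville Brownian motion for tree-weighted and FK–Ising maps. They also obtain convergence under Riemann uniformization for FK maps, including uniform maps. The preprint [HWWM] concerns circle packings of uniform simple triangulations.

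To my knowledge, no scaling limit was known for the walk on uniform quadrangulations.

### Results

Fix $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Let $h$ be the $\gamma$-quantum cone in its circle-average embedding, with area measure $\mu$. Liouville Brownian motion (LBM) is planar Brownian motion time-changed by the additive functional with Revuz measure $\mu$. Let $X$ denote simple random walk.

**Theorem 1.** There are constants $\omega,C>0$ and deterministic $T_n\in[n/C,Cn]$ with the following property. One can couple $h$ with copies $(G_n,o_n)$ of the UIPQ and maps $\varphi_n:V(G_n)\to\mathbb C$ so that the following hold in probability.

**(a)** $(2\omega n)^{-1}\sum_v\deg(v)\,\delta_{\varphi_n(v)}\to\mu$ vaguely.

**(b)** Start $X$ at $o_n$. The conditional law of $(\varphi_n(X_{\lfloor T_nt\rfloor}))_{t\ge0}$ given $(G_n,o_n,\varphi_n)$ converges, for the local uniform topology on paths, to the conditional law given $h$ of LBM started at $0$.

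**(c)** Let $U$ be a disc and $g$ a continuous function. Let $u_n$ be discrete harmonic on $\varphi_n^{-1}(U)$ and equal to $g\circ\varphi_n$ elsewhere. Let $u$ be its continuum analogue. Then $\sup|u_n-u\circ\varphi_n|\to0$.

Taking $g(z)=z$ shows that $\varphi_n$ is asymptotically the Tutte embedding with the same boundary values.

**Theorem 2.** Let $(G,o)$ be the UIPQ.

**(a)** The variables $R_{\rm eff}(o\leftrightarrow\{v:d(o,v)\ge r\})/\log r$, for $r\ge2$, are tight in $(0,\infty)$.

**(b)** $\log d(o,X_n)/\log n\to1/4$ in probability.

As in [BG], I do not prove that $T_n/n$ converges. Nor do I claim joint convergence with the graph metric.

### Method and credit

Section 3 extends Bernardi's bijection for triangulations [Be, BHS] to the UIPQ. Sections 4 and 5 couple the resulting walk with Brownian motion by the dyadic scheme of [KMT], and prove an energy bound with no logarithmic loss. Section 6 identifies the limiting energy, and Section 7 proves the theorems.

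Embedding a map through a strong coupling comes from [GHS2, GH]. The role of moments at Lebesgue-typical points comes from [GMS1], and Holden [Ho] combines the two ideas using a different coupling. Identifying a relaxed energy by a germ zero–one law is also a step in [OA]. No result of the 2026 preprints is used.

## 2. Continuum input

The positive constants $C,c,\beta$ may change from line to line. The notation $O(\ell^{-\infty})$ means faster than every power, and "whp" means with probability tending to one. Similarities act on fields by $h\mapsto h\circ\psi+Q\log|\psi'|$.

Let $\eta$ be an independent whole-plane space-filling SLE$_6$ from $\infty$ to $\infty$, parametrized by $\mu$ with $\eta(0)=0$. Let $Z=(L,R)$ be its boundary length process. For a *mesh* $n$ and an independent uniform $\xi\in[0,1)$, put
$$t_i=(i+\xi)/n,\qquad H_i=\eta([t_{i-1},t_i]).$$
The $H_i$ are the *cells*. The mated-CRT graph $\Gamma'$ on $\mathbb Z$ joins $i<j$ if, for $f=L$ or $f=R$, the minima of $f$ on $[t_{i-1},t_i]$ and on $[t_{j-1},t_j]$ are both at most its minimum on $[t_i,t_{j-1}]$. We use the following known facts.

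**(F1)** [DMS] In suitable units, $Z$ is a Brownian motion with variances $1$ and covariance $1/2$. It determines $(h,\eta)$ up to rotation. Recentring at a fixed time preserves the law of $(h,\eta)$ modulo similarities. The increments of $Z$ along a segment of $\eta$ are determined by that segment and the field near it. Adding $c$ to $h$ multiplies areas by $e^{\gamma c}$ and lengths by $e^{\gamma c/2}$.

**(F2)** [DMS, GMS1] Adjacent cells intersect. The cells meeting a compact connected set span a connected subgraph of $\Gamma'$.

**(F3)** [GHM, HS, GMS2] Modulo parametrization, the law of $\eta$ is invariant under similarities, and a fixed point is a.s. visited once. The curve is a local function of a Gaussian free field (GFF), so its germ at a fixed point is trivial. With probability $1-O(\delta^{\infty})$, every segment in $\mathbb D$ of diameter at least $\delta$ contains a disc of radius $\delta^2$. With probability $1-O(\lambda^{-\beta})$, the curve stays in $\lambda\mathbb D$ between its first and last visits to $\mathbb D$.

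**(F4)** [BP, DMS] Let $g$ be a whole-plane GFF with zero average on $\partial\mathbb D$. On $\mathbb D$, $h$ has the law of $g-\gamma\log|\cdot|$. The variable $\mu_g(\mathbb D)$ has all moments of order less than $3/2$, and $\mu(\mathbb D)$ has some positive moment. For all $q>0$, $\mathbb E\,\mu_g(B(x,\varepsilon))^{-q}\le C_q\varepsilon^{-C_q}$ uniformly in $x\in\mathbb D$. Almost surely, $r^C\lesssim\mu(B(z,r))\lesssim r^\beta$ for $r\le1$, locally uniformly in $z$.

**(F5)** [GHS1, Lemma A.4] With probability $1-O(T^{-\beta})$, all visits to $\mathbb D$ occur during $[-T,T]$.

**(F6)** [DG, Proposition 4.6, with $d_\gamma=4$ and scaling] Fix $r,\varepsilon>0$. Whp, the cells meeting $B(0,r)$ are within $\Gamma'$-distance $n^{1/4+\varepsilon}$ of $H_0$, and the cells disjoint from it are at distance at least $n^{1/4-\varepsilon}$.

By (F3) and (F4), whp all cells meeting a given bounded set have diameter between $n^{-C}$ and $n^{-c}$.

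**A change of measure.** Dilate the cone by an independent log-normal factor; it suffices to prove the theorems for this embedding. The law of $h$ is now equivalent to the law $\mathbb P^*$ of
$$h^0-\gamma\log|\cdot|+\mathbf c,$$
where $h^0$ is a whole-plane GFF normalized on any chosen circle about $0$, and $\mathbf c$ is an independent standard Gaussian.

Indeed, give $\mathbf c$ Lebesgue measure. The circle-average process $h_{e^{-t}}(0)-Qt$ is then a shift-invariant two-sided Brownian motion with drift $\gamma-Q$. Its first zero has Lebesgue law. By Williams' decomposition, the process seen from that zero is the radial part of the cone.

Statements that hold whp, and tightness statements, transfer between the two laws.

## 3. Encoding the UIPQ by an i.i.d. walk

### 3.1 Words

A word in the letters $a,b,c$ builds a triangulation $T$ [Be, BHS]. At each stage, the boundary consists of a side called the *head*, with a stack of sides on its left and another on its right.

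- The letter $a$ glues a triangle to the head and pushes its left free side on the left stack. Its right free side becomes the head.
- The letter $b$ is the mirror image of $a$.
- The letter $c$ pops both stacks and glues the head to the older popped side. The younger one becomes the head.

A *step* is a word $ac^K$ or $bc^K$. It changes the stack heights by $(1,0)-K(1,1)$ or $(0,1)-K(1,1)$. We take i.i.d. steps indexed by $\mathbb Z$, with the first letter chosen fairly and independently of $K$, and
$$\mathbb P(K=k)=\frac9{14}\Big(\frac37\Big)^k\Big(\frac{32}{81}\Big)^{\mathbf 1_{k\ge2}}.\tag{1}$$
Here $\mathbb EK=1/2$ and $\operatorname{Var}K=3/4$. So the walk of stack heights is centred and has the covariance of $Z$.

Give step $i$ an independent uniform label $U_i$. Let $\Gamma$ be the graph on $\mathbb Z$ joining two steps if they are consecutive or if one pops a side pushed by the other. A *labelled ball* in $\Gamma$ records its steps, their order, their labels and the matchings.

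**Proposition 3.** The labelled word determines, covariantly under shifts, a connected locally finite map $G$, a *time* $\tau(e)\in\mathbb Z$ for each edge, a vertex $v_i$ incident to an edge of time $i$, and numbers $D_i$, with the following properties.

- **(E1)** The number of edges of time $i$ lies between $1$ and $W_i$, where $W_i$ is a function of $U_i$ with all moments of order less than $3/2$.
- **(E2)** $\mathbb P(D_0>t)\le Ce^{-t^c}$. Edges sharing an endpoint with an edge of time $i$ have times within $\Gamma$-distance $D_i$ of $i$. The labelled ball of radius $d$ about $i$ determines whether $D_i\le d$, and if so it determines these edges and incidences.
- **(E3)** If $j\sim i$ in $\Gamma$, all edges of time $i$ or $j$ are connected using edges with times within $\Gamma$-distance $D_i$ of $i$. Also $d_G(v_i,v_j)\le D_i$.
- **(E4)** Using extra randomness, one can root $G$ so that it has the law of the UIPQ.

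We let $\omega$ be the mean number of edges of time $0$. The rest of this section proves the proposition.

### 3.2 Exploring a finite map

Tutte's bijection sends a rooted planar map $M$ with $k$ edges to a rooted quadrangulation with $k$ faces. Its vertices are the vertices and faces of $M$, and its edges are the corners of $M$. Give $M$ weight $12^{-k}$. By Tutte's formula, the total weight is $4/3$, and the maps with $k$ edges have weight $\asymp k^{-5/2}$.

A *polygon* is a map whose outer face is bounded by a simple cycle. Give it weight $w=12^{-1/2}$ per inner corner. Monogons then have total weight $4w/3$. We also allow the *trivial digon*, a single edge, with weight $1$.

Take $M$ whose root is not a loop, and slit the root to get a nontrivial digon of the same weight. Call one of its sides the head and the other the *exit*. We maintain a list of unexplored polygons, each with a head and an exit. Their other sides are left or right sides.

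If the first polygon is trivial, write $c$ and delete it. Otherwise, choose an endpoint $x$ of its head by a fair coin, and let $y$ be the other endpoint. Let $F$ be the inner face at the head, and let $e=xv$ be the next edge of $F$ at $x$. Draw a diagonal in $F$ from $v$ to $y$ and remove the triangle $xyv$. This triangle *owns* the corner of $F$ at $x$. There are three cases.

1. **$v$ is an inner vertex.** Write $a$ or $b$ by a fair coin, and choose the new head accordingly.
2. **$v$ is on the boundary and $v\ne x,y$.** The polygon splits in two, and each piece takes a side of the triangle as its head. The piece without the old exit comes first; its exit is its old side ending at $v$. Write $b$ if this is the left piece, and $a$ otherwise.
3. **$v\in\{x,y\}$.** One free side of the triangle is a loop enclosing a monogon. Remove the monogon, make the other free side the head, and write nothing. We call this an *idle move*.

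In every case the remaining polygons are arbitrary, with one restriction: a polygon bordering the new diagonal is nontrivial. The inverse operation glues the triangle back and erases the diagonal.

By induction, this exploration follows the stack rules of Section 3.1. The left sides of the listed polygons form the left stack, and the right sides form the right stack. In addition, between two consecutive polygons, the exit of the first lies in one stack and the head of the second, which is younger, lies in the other. Hence the word is a quadrant walk from $(0,0)$ to $(0,0)$ followed by a final $c$.

Conversely, every such word determines a unique sequence of non-idle moves. Read it backwards. A letter $c$ adds a digon to the list. A letter $b$ is of case 1 if the first polygon has a right side. Otherwise it merges the first two polygons; the second exists because the right stack is nonempty. The letter $a$ is symmetric.

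**The weight of a word.** We sum the weight times the coin probabilities over everything except the word.

An idle move leaving a nontrivial polygon has weight $2w(4w/3)=2/9$, so a run of them has weight $9/7$. Each $a$ or $b$ therefore has weight $9w/7$, with an extra factor $1/2$ in case 1.

A letter $c$ arises in one of two ways. It may end a nonempty run of idle moves, the last of which has $v=y$. This has weight $\frac97\cdot\frac19=\frac17$. Or its polygon may be trivial from the start. This has weight $1$, but requires the polygon to lie behind the side $e$ of the triangle that created it.

Now average over the choice of $x$ in that triangle. If exactly one of its two pieces begins with $c$, the factor is $\frac17+\frac12=\frac9{14}$. If both do, it is
$$\frac17\Big(\frac17+1\Big)=\frac{32}{81}\Big(\frac9{14}\Big)^2.$$
The latter happens exactly when the step has $K\ge2$.

A word with $2k$ steps has $k+1$ letters $c$ and $k$ moves of case 1. If $j$ of its steps have $K\ge2$, its weight is
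$$\Big(\frac{9w}7\Big)^{2k}2^{-k}\Big(\frac9{14}\Big)^{k+1}\Big(\frac{32}{81}\Big)^j=\frac9{14}\Big(\frac{243}{5488}\Big)^k\Big(\frac{32}{81}\Big)^j.\tag{2}$$
**This is exactly $3/2$ times its probability under the i.i.d. law (1).**

### 3.3 The infinite map

We recover $M$ from $T$ as follows. Insert in each edge of $T$ the idle triangles and monogons found while that edge was the head, then erase the diagonals. Assign to triangle $i$ its choice of $x$ and the insertions made while one of its free sides was the head. The insertion at the initial head is negligible below.

By the computation above, these data are independent over $i$ given the word. Their law depends only on the types of the two free sides: never a head, the head of an $a$ or $b$, or the head of a $c$. These types are determined by the $\Gamma$-ball of radius $2$. We can therefore generate the data from $U_i$.

Give time $i$ to the corner owned by triangle $i$ and to the corners of its insertions. Let $v_i$ be the face of $M$ containing the triangle. An insertion consists of a geometric number of idle triangles and Boltzmann monogons. Summing its size over the finitely many types gives (E1). The same rules, applied to the bi-infinite word, define $G$.

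Let $\mathcal A_i$ be the set of triangles of $T$ that lie in the same face of $M$ as some triangle sharing a vertex with triangle $i$. This set is connected in the dual of $T$. Each triangle owns a different corner. So in a finite map, $|\mathcal A_i|$ is at most the number of edges of the quadrangulation within distance $3$ of the edge owned by triangle $i$.

In the UIPQ, the volume of a ball of fixed radius $r$ has a stretched exponential tail. Indeed, the root degree has an exponential tail [BC]. By stationarity along the walk, the probability of a degree larger than $t$ within distance $r$ is at most $\sum_{j\le r}t^j\,\mathbb P(\deg o>t)$.

Now condition the finite exploration to have at least $2k$ steps, and let $k\to\infty$. We compute the limiting local statistics in two ways.

*First computation.* By the local limit theorem for walks in cones [DW], $2k$ i.i.d. steps form a word as in (2) with probability at least $ck^{-5/2}$. To see this, apply the theorem to the two-step walk, from and to a fixed point deep in the quadrant. After normalizing the covariance, the cone has angle $2\pi/3$. The intermediate positions are harmless, since a coordinate increases by at most one per step.

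So the conditioning event has weight at least $ck^{-3/2}$. It forces $M$ to have at least $k$ edges, an event of weight $O(k^{-3/2})$. The conditional law of $M$ thus has bounded density with respect to a mixture of uniform laws on large maps. In large uniform quadrangulations, the proportion of oriented edges with a given neighbourhood converges in probability to its UIPQ probability [St]. The same therefore holds here.

*Second computation.* Given its length, the word is i.i.d. conditioned on an event of polynomial probability. By exponential concentration, the frequencies of finite windows converge to their i.i.d. values. The labels are independent of the word, and $W_0$ is integrable.

The event $|\mathcal A_0|>t$ is witnessed by a finite window. Comparing the two computations gives $\mathbb P(|\mathcal A_0|>t)\le Ce^{-t^c}$. Hence $G$ is locally finite, and its finite neighbourhoods are determined by finite windows.

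Comparing again, we get the UIPQ by biasing the word by the number of edges of time $0$ and rooting at a uniform oriented edge of that time. The biased and unbiased laws agree on shift-invariant events. By [Th] they can be coupled as random shifts of one another, which gives (E4).

Finally put $D_i=100\max\{|\mathcal A_l|+K_l:d_\Gamma(i,l)\le2\}$. Since $\deg_\Gamma(l)\le K_l+3$, stationarity and Cauchy–Schwarz give the tail bound. The remaining claims follow from three observations.

- Triangles adjacent in $T$ are within $\Gamma$-distance $2$.
- An insertion meets the rest of $G$ only at the endpoints of its edge and at the faces containing the two adjacent triangles.
- The sides popped in step $l$ form, with the head, a boundary path. So $\Gamma$-neighbours are joined by a chain of at most $2K_l+3$ triangles within $\Gamma$-distance $1$ of $l$, where $l$ is one of the two neighbours and consecutive triangles share a vertex. The faces of consecutive triangles are within $G$-distance $2$. ∎

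## 4. The coupling

Put $Z^n(s)=\sqrt n\,Z((s+\xi)/n)$, so that step $i$ corresponds to $[i-1,i]$. Cut $\mathbb Z$, with a uniform offset, into *top blocks* whose length is the power of two in $[n^3,2n^3)$. Their dyadic subintervals are called *blocks*. Write $S_I$ and $Z_I$ for the increments of the walk and of $Z^n$ over a block $I$.

The sum and difference of the two coordinates are independent, both for the walk and for $Z$. We couple each of them separately. On a top block, $S_I$ is the quantile transform of $Z_I$. Given $S_I=x$, define the increment on the left half $I'$ as the quantile transform, to its conditional law, of
$$Y_I=Z_{I'}-Z_I/2.$$
The $Y_I$ are independent, so the steps are i.i.d. with law (1). The labels are sampled independently.

Fix a small $a>0$. A block $I$ is *good* if the following hold for all $i\in I$.

- **(G1)** For each $\Gamma$-neighbour $j$ of $i$, some $\Gamma'$-path from $i$ of length at most $|I|^a$ ends at $j$ or leaves $I$.
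- **(G2)** Each $\Gamma'$-neighbour of $i$ in $I$ is joined to $i$ by a $\Gamma$-path in $I$ of length at most $|I|^a$.
- **(G3)** $\min\{D_i,d_\Gamma(i,\mathbb Z\setminus I)\}\le|I|^a$.

The word in $I$ depends on $Z$ far from $I$, but only through $S_I$. A union bound over $S_I$ will remove this dependence.

**Lemma 4.** For a block $I$ of length $\ell$ there is an event "$I$ is *sound*", of probability $1-O(\ell^{-\infty})$. It is determined by the increments of $Z^n$ and the labels in $I$, by a rule depending only on $\ell$ and $a$. If $I$ and all blocks containing it are sound, then $I$ is good. Moreover, the rescaled walk converges to $Z$ locally uniformly in probability.

*Proof.* The one-dimensional steps have span $2$ and exponential moments. For $|y|\le\sqrt\ell\log^2\ell$, the local limit theorem holds with relative error $O(\ell^{-1/2}\log^6\ell)$ [Pe]. Larger deviations have probability at most $e^{-c\log^4\ell}$.

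Let $|x|,|Y_I|\le2\sqrt\ell\log\ell$. Then $\mathbb P(S_I=x)\ge e^{-C\log^2\ell}$ for each possible $x$. In the relevant range, both tails of the conditional midpoint law agree with the Gaussian tails up to the above relative error and a bounded shift. The logarithm of the smaller Gaussian tail has slope at least $c/\sqrt\ell$ in absolute value. Hence
$$S_{I'}-Z_{I'}=\tfrac12(x-Z_I)+O(\log^6\ell).\tag{3}$$
The same holds for the right half, and similarly the error on a top block is $O(\log^6\ell)$.

Call a possible value $x$ *admissible* if $|x-Z_I|\le\ell^{a/2}$. Declare $I$ sound if $\ell$ exceeds a large constant and:

1. $|Z_{I'}|\le|I'|^{1/2}\log|I'|$ for all sub-blocks $I'$ of length at least $\ell^{a/2}/2$;
2. for *every* admissible $x$, running the construction inside $I$ from $x$ makes $I$ good.

By (3), condition 1 passes admissibility from a block to its halves, and it gives admissibility on a top block. This proves the implication in the lemma.

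Condition 1 fails with probability $O(\ell^{-\infty})$. For condition 2, fix one of the polynomially many possible $x$ with $|x|\le2\sqrt\ell\log\ell$. The word built from $x$ is an i.i.d. word conditioned on an event of probability at least $e^{-C\log^2\ell}$. We may therefore discard any event of stretched exponentially small probability for the i.i.d. word. This gives (G3).

If $x$ is admissible and condition 1 holds, admissibility propagates down to length $\ell^{a/2}$. On a block of that length, the walk oscillates by $O(\ell^{a/2})$, because its total increment is of at most this size and its coordinates increase by at most one per step. The same oscillation bound holds for $Z^n$ outside a negligible event. Summing over dyadic scales, the increments of the two paths differ by $O(\ell^{a/2})$ throughout $I$. This also proves the last assertion of the lemma.

For a coordinate $f$, put $d_f(i,j)=f(i)+f(j)-2\min_{[i,j]}f$. We claim that outside a negligible event, for all $i,j\in I$,
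$$d(i,j)\le C\big(d_f(i,j)+\ell^{a/2}\big).\tag{4}$$
Here $d$ is the distance within $I$, in $\Gamma$ for the walk and in $\Gamma'$ for $Z^n$.

To see this, follow the weak running minima forward from $i$ and backward from $j$, until they meet at a minimum of $f$ on $[i,j]$. Successive record steps, or record cells, are within graph distance $2$. After each record there is a fixed positive chance of a further drop by $1$ in the next unit of time. A binomial estimate and a union bound give (4).

Neighbours in either graph have $d_f=O(\ell^{a/2})$ for some coordinate, for both paths. So (4) gives (G2), and (G1) when $j\in I$. If $j\notin I$, then some coordinate never falls more than $O(\ell^{a/2})$ below $f(i)$ between $i$ and one end of $I$. By (4), $i$ is close to the cell containing the Brownian minimum on this interval. That cell has a $\Gamma'$-neighbour outside $I$. ∎

## 5. The energy estimate

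Place each vertex $v$ at $\varphi(v)=\eta(t_i)$, where $i$ is the smallest time of an edge at $v$. This is the map $\varphi_n$ of Theorem 1. We identify vertices with their images when speaking of their location. The *support* of an edge $e$ consists of $H_{\tau(e)}$ and the two endpoints of $e$.

Call $(z,r)$ *regular* if:

- every support meeting $B(z,r)$ has diameter at most $r/100$;
- any two vertices in $B(z,r/2)$ are joined by a path with vertices in $B(z,r)$.

Define
$$s(z)=\sup\{r\le1:(z,r)\text{ is not regular}\},$$
$$N(z)=\#\{e:\text{the support of }e\text{ lies in }B(z,40s(z))\}.$$

**Proposition 5.** Fix $R$. There are events $E_n$, holding whp, on which for all $|z|\le R$,
$$n^{-C}\le s(z)\le n^{-c},\qquad N(z)\le\Lambda_n+N'_n(z).$$
Here $(\Lambda_n)$ is tight and $\sup_{n,\,|z|\le R}\mathbb E^*[N'_n(z)^{5/4}]<\infty$.

*Proof.* **Step 1: good blocks give regular balls.** Suppose that all cells meeting $B(z,2r)$ have diameter at most $\delta$ and belong to one good block $I$, with
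$$|I|^{2a}\delta\le10^{-4}r.\tag{5}$$
Inside $B(z,3r/2)$, by (G1), a step in $\Gamma$ stays in $I$ and moves a distance at most $2|I|^a\delta$. So a $\Gamma$-ball of radius $2|I|^a$ around a cell meeting $B(z,5r/4)$ lies in $I$, and its cells are within $r/1000$ of that cell. By (G3), $D_i\le|I|^a$ for these cells.

Now (E2) gives the first regularity condition. For the second, join the two vertices by a straight segment and apply (F2), (G2) and (E3) in turn. So $(z,r)$ is regular.

Let $E_n$ be the event that:

- the cells meeting $B(0,R+10)$ have diameters in $[n^{-C},n^{-c}]$ and belong to one top block $I_*$;
- all sub-blocks of $I_*$ longer than $n^{1/10}$ are sound.

This holds whp. For small $a$, the criterion (5) gives the upper bound on $s$. The lower bound follows from the sizes of the cells.

**Step 2: the scales around a point.** Work under $\mathbb P^*$, with $h^0$ normalized on the circle of radius $R+10$. Fix $z$. For $k\ge0$ set
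$$B_k=\begin{cases}B(z,2^{-k})&\text{if }|z|\ge2^{1-k}\quad(\text{a far scale}),\\ B(0,3\cdot2^{-k})&\text{otherwise.}\end{cases}$$
These balls are nested. If $B_k=B(w,r)$, put
$$m_k=n\,r^{\gamma Q}e^{\gamma h_r(w)},\qquad \hat h_k=\big(h(w+r\,\cdot)-h_r(w)\big)\big|_{\mathbb D},$$
where $h_r(w)$ is the circle average. After rescaling, $B_k$ carries the field $\hat h_k$ at mesh $m_k$.

The field $\hat h_k$ is independent of $m_0,\dots,m_k$, since the potential of a uniform measure on a circle is constant inside the circle. At a far scale it is a normalized GFF plus a uniformly bounded harmonic function. Otherwise it has the law of $g-\gamma\log|\cdot|$.

The variable $\log m_k$ is Gaussian with variance $\asymp k+1$. Up to a bounded error, its mean decreases with slope between $\gamma(Q-\gamma)\log2$ and $\gamma Q\log2$. Summing the Gaussian densities gives, for all $F\ge0$,
$$\sum_k\mathbb E^*F(m_k)\le C\int_0^\infty F(m)\,\frac{dm}m.\tag{6}$$

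Next, $\log(m_{k+j}/m_k)$ is Gaussian, independent of $m_k$, with mean and variance $O(j)$. By (6), for small $c$ and all $u\ge1$,
$$\mathbb P^*\big(\exists k,\ \exists j\le c\log u:\ m_k>u,\ m_{k+j}\le\sqrt u\big)\le C/u.\tag{7}$$

Finally, apply (F3) with $\delta=m^{-c_0}$, and the negative moments in (F4), for a small constant $c_0$. Given $m_0,\dots,m_k$ with $m_k=m\ge1$, outside an event of probability $Cm^{-20}$,
$$\begin{gathered}\text{every segment of }\eta\text{ meeting }B(z,2^{-k-1})\text{ and lasting at most }\sqrt m\text{ steps}\\ \text{has diameter at most }C2^{-k}m^{-c_0}.\end{gathered}\tag{8}$$

**Step 3: the block containing $z$.** Let $I_\ell$ be the block of length $\ell\le n^{1/10}$ during which $z$ is visited. We claim that on $E_n$, outside an event of probability $C_a\ell^{-\beta}$,
$$I_\ell\text{ is good, and contains all cells meeting any }B_k\text{ with }m_k\le\ell^{1/8}.\tag{9}$$
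The exponent $\beta$ does not depend on $a$.

Let $\kappa(u)$ be the first $k$ with $m_k\le u$. For $u\le\sqrt n$, the event $\kappa(u)=0$ has probability $O(n^{-\infty})$.

First take $k=\kappa(\ell^4)$. By (7) we may assume $m_k>\ell^2$. By (8) we may then assume that the image of $I_\ell$ lies in $B(z,2^{-k-1})$. Let $Y$ be the conditional expectation, given $(h,\eta)$, of the number of unsound blocks of length $\ell$ with image in this ball. Since the grid has a uniform offset, (F1) shows that $Y$ is a function of $m_k$, $\hat h_k$ and the rescaled curve.

Consider the same count in the unit disc of the circle-average cone, at any mesh $m\le\ell^4$. By (F5) with $T=\ell$ and Lemma 4,
$$\mathbb E[Y\wedge1]\le C\ell^{-\beta}+\ell^5\,O(\ell^{-\infty}).$$
This applies directly at a scale which is not far.

At a far scale, compare $\hat h_k$ with the cone on $B(1/2,1/4)$, rescaled to $\mathbb D$. Each field is a zero-boundary GFF plus an independent harmonic function whose $C^1$ norm on $\frac34\mathbb D$ has Gaussian tails. By Cameron–Martin and Cauchy–Schwarz, a $[0,1]$-valued function of the field on $\frac12\mathbb D$ with mean $p$ for one field has mean at most $Cp^c$ for the other.

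Thus $I_\ell$ is unsound with probability at most $C_a\ell^{-\beta}$. Summing over the larger blocks and using $E_n$ proves the first half of (9).

Now take $\kappa=\kappa(\ell^{1/4})$. Each of the following fails with probability $O(\ell^{-\beta})$.

- $n\mu(B_\kappa)\le\sqrt\ell$, by (F4).
- Every $k$ with $m_k\le\ell^{1/8}$ is at least $k_1:=\kappa+\lfloor c\log\ell\rfloor$, by (7).
- The curve stays in $B_\kappa$ between its first and last visits to $B_{k_1}$, by (F3).

All the relevant cells then lie in a window of at most $\sqrt\ell+2$ steps. The independent grid cuts this window with probability $O(\ell^{-1/2})$. This proves (9).

**Step 4: moments.** Call $k$ *bad for $z$* if some $(z',r)$ is not regular, where $|z'-z|\le2^{-k-3}$ and $10^{-4}2^{-k}\le r\le2^{-k-3}$.

Choose $A\ge\max(8,20/\beta)$, and then $a<c_0/(60A)$. For a scale $k$, let $\ell$ be the least power of two with $\ell\ge m_k^A$. Use the block $I_\ell$ if $\ell\le n^{1/10}$, and $I_*$ otherwise. In both cases its length is at most $Cm_k^{30A}$. So for large $m_k$, (8) and (9) imply (5), and $k$ is not bad. Summing the failure probabilities by (6), and over dyadic $\ell$, gives
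$$\mathbb P^*\big(E_n,\ \exists\text{ bad }k\text{ with }m_k\ge M\big)\le CM^{-20}.\tag{10}$$

Put $N_k(z)=\sum_{i:H_i\subset B_k}W_i$. This sum has at most $n\mu(B_k)$ terms, and the $W_i$ are independent of $(h,\eta,\xi)$. At a far scale, Minkowski's inequality and (F4) give $\mathbb E^*[N_k^{7/5}\mid m_k]\le Cm_k^{7/5}$.

Let $N'_n(z)$ be $\mathbf 1_{E_n}$ times the maximum of $N_k(z)$ over bad far scales. By (6) and (10),
$$\mathbb P^*(N'_n(z)>t)\le CM^{-20}+C(M/t)^{7/5}.$$
With $M=t^{1/15}$ this is $O(t^{-1.3})$, so the $5/4$-moment is bounded.

Let $\Lambda_n$ be the maximum of $N_k(0)$ over scales bad for $0$. The same argument, with a small moment in place of $7/5$, shows that $\Lambda_n$ is tight.

Finally choose $k$ with $2^{-k-2}<40s(z)\le2^{-k-1}$. This scale is bad for $z$, and $N(z)\le N_k(z)$. If it is not far, then $k-4$ is bad for $0$ and $N_k(z)\le N_{k-4}(0)$. ∎

Proposition 5 implies that, for each $R$ and $\alpha>0$, the following variables are tight:
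$$\|N\|_{L^{5/4}(B(0,R))},\qquad \sup_{r\le R}r^{\alpha-2}\!\int_{B(0,r)}\!N,\qquad \frac1{\log n}\sum_{\substack{r\text{ dyadic}\\ n^{-C}\le r\le R}}r^{-2}\!\int_{B(0,40r)}\!N.\tag{11}$$
For the second, bound the supremum by a sum over dyadic $r$ and take expectations of the terms involving $N'_n$.

## 6. Homogenization

Write $\mathcal E(f)=\sum_e|\nabla f(e)|^2$, and $\mathcal E(f;A)$ for the sum over a set $A$ of edges.

### 6.1 Deterministic estimates

We work in a bounded region, on the event of Proposition 5. Tile it by the maximal dyadic squares $S$ whose side $|S|$ satisfies $|S|\le\inf_Ss$. Write $\lambda S$ for the concentric dilate of $S$.

The parent of $S$ contains a point $z_S$ with $s(z_S)<2|S|$, so $(z_S,32|S|)$ is regular. Let $E_S$ be the set of edges with an endpoint in $B(z_S,32|S|)$. Then:

- $\#E_S\le\inf_SN$;
- the vertices in $9S$ are connected by $E_S$;
- an edge whose support meets $S$ has both endpoints in $3S$.

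In particular $3S$ contains a vertex $v_S$. Extend a function $f$ on vertices to the plane by setting $\bar f=f(v_S)$ on $S$.

Let $x_e$ be an endpoint of $e$, and put $\rho(e)=\max\{|S|:e\in E_S\}$. The length of $e$ is at most $\rho(e)$, and $\rho(e)\le n^{-c}$. For any set $A$ of edges,
$$\sum_{e\in A}\rho(e)^2\le\int_{\bigcup_{e\in A}B(x_e,40\rho(e))}N.\tag{12}$$

For a compact connected set $K$, let $V(K)$ consist of the vertices in those $3S$ that meet $K$. It includes the endpoints of every edge whose support or straight segment meets $K$. If $3S$ meets $3S'$ and $|S'|\le|S|$, then $3S'\subset9S$. So the corresponding sets $E_S$ connect $V(K)$, and
$$\operatorname{osc}_{V(K)}f\le\sum_{e:\ \operatorname{dist}(x_e,K)\le40\rho(e)}|\nabla f(e)|.\tag{13}$$

We use two averages of (13), each followed by Cauchy–Schwarz and (12).

*Translates of a segment.* For a bounded set $B$, with $(|y|+o(1))$-neighbourhood $B'$,
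$$\int_B\operatorname{osc}_{V([z,z+y])}f\,dz\le C(|y|+o(1))\Big(\int_{B'}N\Big)^{1/2}\mathcal E(f)^{1/2}.\tag{14}$$

*Segments from a point.* Let $x\in H_i$, and let $v$ be an endpoint of an edge of time $i$. Fix $\delta>0$, and let $f^\delta(x)$ be the average of $\bar f$ over $B(x,\delta)$. For dyadic $r$ put
$$A_r(x)=\{e:r/2<|x_e-x|+\rho(e)\le r\}.$$
The segment from $x$ to a uniform point of $B(x,\delta)$ passes within $40\rho(e)$ of $x_e$ with probability at most $C\rho(e)/r$ when $e\in A_r(x)$. Hence, for large $n$,
$$|f(v)-f^\delta(x)|\le C\sum_{n^{-C}\le r\le4\delta}\Big(r^{-2}\int_{B(x,40r)}N\Big)^{1/2}\mathcal E(f;A_r(x))^{1/2}.\tag{15}$$

### 6.2 The limiting energy

Let $\zeta$ be an independent uniform variable on $[0,1]$. Below, $J$ ranges over the intervals $\zeta+2^{-k}[j,j+1)$ with $k\ge0$.

Let $G_J$ consist of the edges whose time $i$ has the following property: every step $l$ within $\Gamma$-distance $D_i$ of $i$ has $t_l\in J$. By (E2), the graph $G_J$ is determined by the labelled word in $J$. For a continuous function $q$ on $\bar J$, define
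$$\mathcal X_n(J,q,\delta)=\inf\big\{\mathcal E(f;G_J):\ |f(v)-q(t_{\tau(e)})|\le\delta\text{ for all }e\in G_J,\ v\in e\big\}.$$
This variable does not involve the embedding.

From any sequence of meshes, extract a subsequence along which the following converge jointly in law with $(h,\eta,Z,\mu,\zeta)$:

- the variables $\mathcal X_n(J,q,\delta)\in[0,\infty]$, for rational $\delta$ and rational polynomials $q$ in $t-\inf J$;
- the measures $N\,dz$ and the variables (11);
- the other tight quantities used in Section 7.

By Skorokhod's theorem we may assume almost sure convergence. The copies of $(h,\eta)$ then depend on $n$ and converge; we suppress this in the notation. By (11), $N$ converges weakly in $L^{5/4}_{\rm loc}$ to some $N_\infty$.

Call a sequence $f_n$ *bounded* if $\sup|f_n|$ and $\mathcal E(f_n)$ are bounded. By (14) and the Kolmogorov–Riesz criterion, $\bar f_n$ is then relatively compact in $L^1_{\rm loc}$. Every limit $f$ satisfies, for bounded open $B$,
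$$|Df|(B)\le C\Big(\int_BN_\infty\Big)^{1/2}\limsup_n\mathcal E(f_n)^{1/2}.\tag{16}$$
In particular $Df$ is absolutely continuous, so $f\in W^{1,1}_{\rm loc}$.

**Proposition 6.** There is a deterministic $\sigma\in(0,\infty)$, possibly depending on the subsequence, such that a.s. the following hold.

1. For $g\in C_c^\infty$ there are $g_n$, supported in any given neighbourhood of $\operatorname{supp}g$, with $\sup|g_n-g\circ\varphi|\to0$ and $\mathcal E(g_n)\to\sigma\int|\nabla g|^2$.
2. If $f_n$ is bounded and $\bar f_n\to f$ in $L^1_{\rm loc}$, then $\liminf\mathcal E(f_n)\ge\sigma\int|\nabla f|^2$.

*Proof.* **Step 1: a relaxed energy.** For $g\in C^1(\mathbb C)$ set
$$\mathcal E_J(g)=\lim_{\delta\downarrow0}\liminf_n\mathcal X_n(J,g\circ\eta,\delta).$$
Approximating $g\circ\eta$ by polynomials shows that $\liminf$ may be replaced by $\limsup$. It also shows that $\mathcal E_J(g)$ is a Borel function of $g\circ\eta|_J$ and the limiting family $\mathcal X(J)$. Thus $\mathcal E_J(g)$ is the least limiting energy on $G_J$ among sequences at uniform distance $o(1)$ from $g\circ\varphi$, and some such sequence $f_n^J$ attains it.

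Adding $(g-g')\circ\varphi$ to a competitor and using (12) gives
$$\big|\mathcal E_J(g)^{1/2}-\mathcal E_J(g')^{1/2}\big|\le\sup_{\eta(J)}|\nabla(g-g')|\,\Big(\int_{\eta(J)}N_\infty\Big)^{1/2}.\tag{17}$$

We claim that $\mathcal E_J(g)$ is additive in $J$. Superadditivity follows by restriction.

For the converse, let $U_J$ be the open set of points visited only in the interior of $J$. It has full Lebesgue measure in $\eta(J)$. By Step 1 of Proposition 5, all edges near a compact subset of $U_J$ eventually belong to $G_J$.

Given finitely many disjoint intervals $J$, take $\chi_J\in C_c^\infty(U_J)$ with values in $[0,1]$. Omitting composition with $\varphi$, put
$$f_n=g+\sum_J\chi_J\,(f_n^J-g).\tag{18}$$
On each edge, $\nabla f_n$ is a convex combination of $\nabla f^J_n$ and $\nabla g$, up to an error $o(1)\rho(e)$. By (12), its limiting energy on the union of the intervals is at most
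$$\sum_J\Big(\mathcal E_J(g)+C_g\int_{\eta(J)}(1-\chi_J)N_\infty\Big).$$
Letting $\chi_J\uparrow1$ proves additivity.

For $g(z)=p\cdot z$, additivity and (17) give $\mathcal E_J(g)=\int_{\eta(J)}a_p(z)\,dz$ for a density $a_p\le|p|^2N_\infty$. Let $J_k(z)$ be the interval of length $2^{-k}$ during which $z$ is visited. By martingale convergence, for a.e. $z$,
$$a_p(z)=\lim_{k\to\infty}\frac{\mathcal E_{J_k(z)}(g)}{\operatorname{Area}\eta(J_k(z))}.\tag{19}$$

**Step 2: the density is constant.** Consider the pair formed by $\mathcal X_n(J,\cdot,\cdot)$ and the rescaled walk increments on $J$. It is a function of the labelled steps in $J$. Hence these pairs are independent for disjoint intervals, they are independent of the remaining steps, and their law depends only on $|J|$. Here we round $J$ to a fixed number of steps, which by Step 1 does not affect $\mathcal E_J$.

The rescaled walk converges to $Z$. So, given $(Z,\zeta)$, the families $\mathcal X(J)$ for disjoint intervals are independent. The conditional law of $\mathcal X(J)$ depends only on $|J|$ and the increments of $Z$ on $J$. By (F1), the same holds given $(h,\eta,\zeta)$.

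By (19), $a_p(z)$ and $a_p(w)$ are conditionally independent for a.e. pair $(z,w)$. For any disc $B$, the integral $\int_B\arctan a_p$ therefore has zero conditional variance. Thus $a_p$ is a function of $(h,\eta,\zeta)$.

The conditional law of $\mathcal E_J(g)$ is therefore a point mass. Its location is a fixed Borel function of $|J|$ and the increments of $Z$ and $\eta$ on $J$, since adding a constant to $g$ changes nothing.

By (19) and (F1), $a_p(z)$ is a fixed function of three germs:

- the germ of $h(z+\cdot)$ at $0$;
- the germ of $\eta-z$ at $0$;
- the position of the grid relative to the visit time of $z$, modulo $2^{-k}$ as $k\to\infty$.

Under $\mathbb P^*$ these are independent, and each is trivial. Hence $a_p(z)$ is deterministic. The laws of the germs at different points $z\ne0$ are equivalent, so $a_p(z)$ is a.e. constant in $z$.

Rotating $(h,\eta)$ about $0$ preserves its joint law with $\mathcal X$. Also $a_{tp}=t^2a_p$. Therefore $a_p=\sigma|p|^2$ for a deterministic $\sigma<\infty$. Subdividing $J$ and using (17), we obtain a.s., for all $J$ and $g\in C^1$,
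$$\mathcal E_J(g)=\sigma\int_{\eta(J)}|\nabla g|^2.\tag{20}$$

Now apply (18) with short intervals covering all visits to a small neighbourhood of $\operatorname{supp}g$. A diagonal argument gives the functions in part 1, with $\limsup\mathcal E(g_n)\le\sigma\int|\nabla g|^2$. Then (16) forces $\sigma>0$. The matching lower bound follows from part 2.

**Step 3: the lower bound.** Pass to a subsequence realizing the lower limit, along which the measures $\sum_e|\nabla f_n(e)|^2\delta_{t_{\tau(e)}}$ converge vaguely to a measure $\lambda$ on $\mathbb R$. Let $\vartheta$ be the pullback of Lebesgue measure by $\eta$.

By the Lusin–Whitney theorem for $W^{1,1}$ functions, almost all of $\mathbb C$ is covered by countably many compact sets $K$, on each of which $f=g$ and $\nabla f=\nabla g$ for some $g\in C^1$. Fix such $K$ and $g$.

Let $f'_n$ be $f_n$ truncated to $[g-\delta_n,g+\delta_n]$, where $\delta_n\to0$ slowly. By (14) with $y=0$, the squares $S$ for which $3S$ contains a truncated vertex cover a vanishing part of $K$. On each edge, $\nabla f'_n$ lies between $\nabla f_n$ and $\nabla g$. It equals $\nabla f_n$ if neither endpoint is truncated.

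Using $f'_n$ as a competitor in (20), together with the uniform integrability of $N$, we get
$$\sigma\int_{\eta(J)}|\nabla g|^2\le\lambda(\bar J)+C_g\int_{\eta(J)\setminus K}N_\infty.$$
This holds for all $J$, hence as an inequality between measures. Restricting it to $\eta^{-1}(K)$ gives $\lambda\ge\sigma(|\nabla f|^2\circ\eta)\,\vartheta$ there. The sets $K$ cover almost all of $\mathbb C$, so part 2 follows. ∎

## 7. Proofs of the theorems

We remain on the subsequence of Section 6.2. Each limit below is a function of the continuum variables, so joint convergence in law with those variables gives convergence in probability on the original space.

### 7.1 Theorem 1(a) and (c)

Part (a) follows from the ergodic theorem for the number of edges of time $i$, since supports are uniformly small on bounded sets.

For (c), the maximum principle lets us take $g\in C_c^\infty$ and replace the boundary values by the functions $g_n$ of Proposition 6.

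Say that a bounded sequence $f_n$ *converges in energy* to $f$ if $\bar f_n\to f$ and $\mathcal E(f_n)\to\sigma\int|\nabla f|^2$. By the parallelogram identity and Proposition 6(2), this is preserved under sums and differences.

For $\psi\in C_c^\infty(U)$, the function $g_n+\psi_n$ competes with the minimizer $u_n$. Hence $\limsup\mathcal E(u_n)\le\sigma\int|\nabla u|^2$. Every limit point of $\bar u_n$ equals $g$ outside $U$. By Proposition 6(2) and the Dirichlet principle, $u_n$ converges in energy to $u$.

Suppose that $u_n(y_n)\ge u(y_n)+\varepsilon$ for vertices $y_n\to x$. Choose $r$ so that $u$ oscillates by less than $\varepsilon/8$ on $B(x,2r)$. Take $v\in C_c^\infty$ with $\sup|u-v|<\varepsilon/8$, and put $w_n=u_n-v_n$.

By the maximum principle, there is a path from $y_n$ to the complement of $U$ on which $u_n\ge u_n(y_n)$. The boundary values prevent it from ending in $B(x,2r)$. So it crosses each circle about $x$ with radius in $[r/2,r]$, and $w_n\ge\varepsilon/2$ at the crossing. Integrating (13) over these circles gives
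$$\int_{r/2<|z-x|<r}(\varepsilon/2-\bar w_n)_+\,dz\le C_r\,\mathcal E(w_n)^{1/2}.$$
In the limit, $c\varepsilon r^2\le C_r\|\nabla(u-v)\|_2$. This is false when $v$ is close enough to $u$. The same argument applies to $-u_n$. This proves (c), for all $U$ and $g$ simultaneously.

### 7.2 From Lebesgue measure to the degree measure

Put $\pi_n(v)=\deg(v)/n$ and $\pi=2\omega\mu$. Since $\mu$ is singular with respect to Lebesgue measure, we need one more estimate. Sobolev functions are taken in their quasi-continuous versions.

**Lemma 7.** If $f_n$ is bounded and $\bar f_n\to f$, then for all $\chi,\psi\in C_c$,
$$\int\chi\,|f_n-\psi|^2\,d\pi_n\to\int\chi\,|f-\psi|^2\,d\pi.$$

*Proof.* For $A\subset[-Tn,Tn]$, Hölder's inequality and (E1) bound the number of edges with times in $A$ by $Kn(|A|/n)^{1/5}$, with $K$ tight. Combine this with (F4) and the bound on cell diameters. After decreasing $\beta$, we get, locally uniformly in $z$ and for $n^{-C}\le r\le1$,
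$$\#\{e:H_{\tau(e)}\cap B(z,r)\ne\emptyset\}\le Knr^\beta.\tag{21}$$

Put
$$\Theta_n(t)=\sup_{r\le1}r^{\beta/2-2}\int_{B(\eta(t),40r)}N.$$
By (11), $\Theta_n(0)$ is tight. The coupling is invariant in law under time shifts. The function $N$ is covariant under similarities, because whp the cutoff $r\le1$ in the definition of $s$ plays no role. By (F1), $\Theta_n(t)$ is tight for every $t$.

We include the laws of $\Theta_n$ under Lebesgue measure on $[-T,T]$ among the convergent quantities of Section 6.2. For large $M$, the edges whose time interval contains no $t$ with $\Theta_n(t)\le M$ then carry arbitrarily little $\pi_n$-mass in any bounded region.

For each remaining edge $e$, apply (15) to its endpoints with $x=x(e)=\eta(t)$, where $\Theta_n(t)\le M$. By (21),
$$\frac1n\sum_e\mathcal E\big(f_n;A_r(x(e))\big)\le Kr^\beta\,\mathcal E(f_n).$$
By Cauchy–Schwarz, these edges contribute at most
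$$C\sqrt{MK\mathcal E(f_n)}\sum_{r\le4\delta}r^{\beta/4}+o(1)$$
to $\int|f_n-f_n^\delta|\,d\pi_n$. This tends to $0$ with $\delta$.

Finally, $f_n^\delta\to f^\delta$ locally uniformly. Also $f\in H^1_{\rm loc}$ by Proposition 6, so $f^\delta\to f$ quasi-everywhere, and hence $\mu$-a.e. ∎

### 7.3 Theorem 1(b)

Run the walk in continuous time at rate $n$. Its Dirichlet form on $L^2(\pi_n)$ is $\mathcal E$. LBM at speed $\sigma/\omega$ has the form $\sigma\int|\nabla f|^2$ on $L^2(\pi)$. The domain of this form consists of the $H^1_{\rm loc}$ functions in $L^2(\pi)$ with $\nabla f\in L^2$, and $C_c^\infty$ is a core [GRV; FOT, §6.2].

**Finite-dimensional distributions.** Fix $g\in C_c^\infty$ and $\lambda>0$. The resolvent $u_n=\lambda R^n_\lambda g$ minimizes
$$\mathcal E(u)+\lambda\|u-g\|^2_{\pi_n},$$
and is a bounded sequence. Proposition 6(2) and Lemma 7 give lower semicontinuity of both terms at every limit point. Proposition 6(1) bounds the upper limit of the minima by the continuum minimum.

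Hence the only limit point is $u=\lambda R_\lambda g$, and both terms converge. With Lemma 7 this gives
$$\|u_n-\psi\|_{\pi_n}\to\|u-\psi\|_\pi\qquad\text{for all }\psi\in C_c.$$
This is strong convergence of the resolvents, which implies strong convergence of the semigroups [KS, Theorem 2.4].

Multiplication by bounded continuous functions preserves strong convergence. So the functions $x\mapsto\mathbb E_x\prod_jg_j(X_{s_j})$, with $g_j\in C_c$, converge strongly to their continuum analogues.

**Tightness.** By the resolvent equation, $\mathcal E(u_n,g_n)=\lambda\langle g-u_n,g_n\rangle_{\pi_n}$ converges to its continuum value. Thus
$$\mathcal E(g_n-u_n)+\|g_n-u_n\|^2_{\pi_n}$$
converges to a number that tends to $0$ as $\lambda\to\infty$. We use the standard capacity inequality [FOT]
$$\mathbb P_{\pi_n}\Big(\sup_{s\le T}|f(X_s)|>\varepsilon\Big)\le e^T\varepsilon^{-2}\big(\mathcal E(f)+\|f\|^2_{\pi_n}\big).$$
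It shows that $g(X)$ is uniformly close in probability to $u_n(X)$, for any initial law bounded by a constant times $\pi_n$. The process $u_n(X)$ is a martingale plus a drift of rate at most $2\lambda\|g\|_\infty$. By [EK, Theorems 3.9.1 and 3.9.4], the embedded walks are tight as paths in the Riemann sphere.

**The starting point.** Choose $t$ uniformly in $[0,1]$, and start the walk at $v_i$, where $t\in[t_{i-1},t_i]$. The law of $v_i$ is at most $\pi_n$. The two preceding steps show that the quenched law converges, in measure in $t$, to that of LBM from $\eta(t)$ at speed $\sigma/\omega$. This limit is continuous, so the convergence holds in the local uniform topology.

Recentre at $t$ using (F1). The similarity involved does not depend on $n$, so the same convergence holds in probability for the walk started at $v_0$.

By recurrence, the walk from the root reaches $v_0$. The number of steps and the edge times it uses have a law independent of $n$. This initial piece therefore disappears in the limit. The law of large numbers returns us to discrete time.

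**The clock.** Let $\theta_n$ be the number of steps needed to leave $\mathbb D$, and let $\theta$ be the exit time of LBM from $\mathbb D$. For large $n$, define $T_n$ by
$$\mathbb Ee^{-\theta_n/T_n}=\mathbb Ee^{-\theta}.$$
Along our subsequence, $T_n/n\to\omega/\sigma\in(0,\infty)$. Every sequence has such a subsequence. So $T_n\asymp n$, and (b) holds along the full sequence. ∎

### 7.4 Theorem 2

**(a)** Let $\mathcal R_n$ be the resistance from $v_0$ to the vertices outside $B(0,1/2)$. Let $\Sigma_n$ be the sum in the third expression of (11), with $R=4$. Then $\Sigma_n/\log n$ is tight.

Apply (15) to the equilibrium potential, with $x=0$ and $\delta=1$. Its left side is at least $1/2$. The sets $A_r(0)$ are disjoint, so Cauchy–Schwarz gives $\mathcal R_n\le C\Sigma_n$.

Conversely, truncate $\log(1/(2|\varphi|))$ to $[0,c\log n]$, with $c$ small. This function equals $c\log n$ at $v_0$, and its gradient on $A_r(0)$ is at most $C\rho(e)/r$. By (12), its energy is at most $C\Sigma_n$. Hence $\mathcal R_n\ge c(\log n)^2/\Sigma_n$.

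Edges meeting $\mathbb D$ have length at most $n^{-c}$, and whp $\mathbb D$ contains fewer than $n^2$ vertices. So the component of $v_0$ in $B(0,1/2)$ contains the graph ball of radius $n^{c/2}$ and is contained in the ball of radius $n^2$. Replacing $v_0$ by $o$ changes distances and resistances by tight amounts. This proves (a).

**(b)** Use mesh $n$. By Theorem 1(b), $|\varphi(X_n)|$ is tight in $(0,\infty)$. Let $i$ be the time of the next edge crossed by the walk. By (F6), $d_{\Gamma'}(0,i)=n^{1/4+o(1)}$ in probability.

For every $a>0$, whp the top block containing $0$ is good and contains $[-n^2,n^2]$, and $D_j\le n^a$ throughout it. By (F6) at mesh $n^{3/2}$, the $\Gamma'$-paths from $0$ of length at most $n^{1/3}$ stay in that block.

Now (G1) and (G2) compare $d_{\Gamma'}(0,i)$ with $d_\Gamma(0,i)$. Likewise (E2) and (E3) compare the latter with $d_G(v_0,v_i)$. Each comparison loses a factor $n^{O(a)}$. Hence $d_G(v_0,v_i)=n^{1/4+o(1)}$ in probability.

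The biased law in Section 3.3 is unimodular, with its marks, by shift invariance of the word. It is therefore stationary along the walk, so $d_G(X_n,v_i)$ is tight. So is $d_G(o,v_0)$, and (b) follows. ∎

## References

- [BC] I. Benjamini, N. Curien, *Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points*, GAFA (2013).
- [Be] O. Bernardi, *Bijective counting of Kreweras walks and loopless triangulations*, JCTA (2007).
- [BG] N. Berestycki, E. Gwynne, *Random walks on mated-CRT planar maps and Liouville Brownian motion*, CMP (2022).
- [BHS] O. Bernardi, N. Holden, X. Sun, *Percolation on triangulations: a bijective path to Liouville quantum gravity*, Mem. AMS (2023).
- [BP] N. Berestycki, E. Powell, *Gaussian free field and Liouville quantum gravity*, arXiv:2404.16642.
- [CM] N. Curien, C. Marzouk, *How fast planar maps get swallowed by a peeling process*, ECP (2018).
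- [DG] J. Ding, E. Gwynne, *The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds*, CMP (2020).
- [DMS] B. Duplantier, J. Miller, S. Sheffield, *Liouville quantum gravity as a mating of trees*, Astérisque (2021).
- [DW] D. Denisov, V. Wachtel, *Random walks in cones*, Ann. Probab. (2015).
- [EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*.
- [FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*.
- [GH] E. Gwynne, T. Hutchcroft, *Anomalous diffusion of random walk on random planar maps*, PTRF (2020).
- [GHM] E. Gwynne, N. Holden, J. Miller, *An almost sure KPZ relation for SLE and Brownian motion*, Ann. Probab. (2020).
- [GHS1] E. Gwynne, N. Holden, X. Sun, *A distance exponent for Liouville quantum gravity*, PTRF (2019).
- [GHS2] E. Gwynne, N. Holden, X. Sun, *A mating-of-trees approach for graph distances in random planar maps*, PTRF (2020).
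- [GM] E. Gwynne, J. Miller, *Random walk on random planar maps: spectral dimension, resistance and displacement*, Ann. Probab. (2021).
- [GMS1] E. Gwynne, J. Miller, S. Sheffield, *The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity*, Ann. Probab. (2021).
- [GMS2] E. Gwynne, J. Miller, S. Sheffield, *Harmonic functions on mated-CRT maps*, EJP (2019).
- [GN] O. Gurel-Gurevich, A. Nachmias, *Recurrence of planar graph limits*, Ann. Math. (2013).
- [GRV] C. Garban, R. Rhodes, V. Vargas, *On the heat kernel and the Dirichlet form of Liouville Brownian motion*, EJP (2014).
- [Ho] N. Holden, *The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity*, arXiv:2610.10501.
- [HS] N. Holden, X. Sun, *SLE as a mating of trees in Euclidean geometry*, CMP (2018).
- [HWWM] W. Huang, R. Wang, Y. Wu, D. Meng, *Le Gall's metric conjecture for circle packings of uniform simple triangulations*, arXiv:2612.01876.
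- [HY] N. Holden, P. Yu, *The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity*, arXiv:2610.10505.
- [KMT] J. Komlós, P. Major, G. Tusnády, *An approximation of partial sums of independent RV's, and the sample DF. I*, Z. Wahrsch. (1975).
- [KS] K. Kuwae, T. Shioya, *Convergence of spectral structures*, Comm. Anal. Geom. (2003).
- [Mé] L. Ménard, *The two uniform infinite quadrangulations of the plane have the same law*, arXiv:0812.0965.
- [OA] OpenAI, preprints in result 211, *Geometry, diffusion, and spectra of random planar maps*, github.com/openai/math (2026); for the zero–one step, *Spectral convergence for critical FK–Ising planar maps*.
- [Pe] V. Petrov, *Sums of Independent Random Variables*; W. Richter, *Local limit theorems for large deviations*, Theory Probab. Appl. (1957).
- [St] B. Stufler, *Quenched local convergence of Boltzmann planar maps*, J. Theoret. Probab. (2022).
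- [Th] H. Thorisson, *Transforming random elements and shifting random fields*, Ann. Probab. (1996).
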